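\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Local spectral expanders of polynomial degree]{Local spectral expanders with degree polynomial in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a constant factor in the exponent, the smallest degree of an infinite family of $d$-dimensional $\lambda$-local spectral expanders when $\lambda$ is a small constant and $d$ grows. The answer is $d^{\Theta(1/\lambda)}$, both for one-sided and for two-sided expansion. For $\lambda<1/2$, the previously known families have degree $\exp(\Omega(d^2))$.

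The upper bound comes from an operation that turns a $k$-dimensional expander into an $O(1/k)$-expander of any dimension, at a polynomial cost in the degree. The lower bound comes from an inequality relating the distance between two facets to the weight of their intersection.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a finite, pure $d$-dimensional simplicial complex with positive weights on its facets. It is called a one-sided $\lambda$-local spectral expander if the random walk on the $1$-skeleton of each link, including $X$ itself, has all its non-trivial eigenvalues in $[-1,\lambda]$. It is called two-sided if they lie in $[-\lambda,\lambda]$. The condition originates in the work of Garland \cite{Gar}. In applications one wants arbitrarily large expanders of this kind in which each vertex lies in few facets. For graphs, the Alon--Boppana bound and Ramanujan graphs say how few. The corresponding problem in higher dimension is to find how the optimal degree depends on $d$.

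For $\lambda<\frac12$, bounded-degree families were obtained from affine buildings by Lubotzky, Samuels and Vishne \cite{LSV}, and from coset geometries by Kaufman and Oppenheim \cite{KO} and O'Donnell and Pratt \cite{OP}. Two-sided expanders are obtained from these by passing to skeleta \cite{DK}. All these families have degree $\exp(\Omega(d^2))$, and to our knowledge no smaller degree was known for any fixed $\lambda<\frac12$. The product constructions of Liu, Mohanty and Yang \cite{LMY} and Golowich \cite{Gol} have degree exponential in $d$, but they do not go below $\lambda=\frac12$.

In the other direction, Dikstein and Hopkins \cite{DH} took up the problem of the optimal degree and proved super-exponential lower bounds for certain classes of high dimensional expanders, subject to regularity and strong expansion hypotheses.

We solve the problem for fixed $\lambda$, up to an absolute constant in the exponent. The optimal degree is polynomial in $d$, and the exponent is of order $1/\lambda$.

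\subsection{The optimal degree}

For a face $\tau$, let $w(\tau)$ be the total weight of the facets that contain $\tau$, and let $w_{\min}$ be the least weight of a facet. The \emph{degree} of $X$ is
$$\deg X=\max_{v\in X(0)}\frac{w(v)}{w_{\min}}.$$
If the weights are constant, this is the largest number of facets at a vertex. In general it counts these facets with multiplicity, and so it is an upper bound for their number.

Let $\Delta(d,\lambda)$ be the infimum of all $D$ for which there are $d$-dimensional two-sided $\lambda$-local spectral expanders of degree at most $D$ with arbitrarily many vertices. Define $\Delta^+(d,\lambda)$ in the same way for one-sided expanders, so that $\Delta^+(d,\lambda)\le\Delta(d,\lambda)$.

\begin{theorem}\label{main}
Let $d\ge1$ and $0<\lambda<1$, and put $k=\lceil 14/\lambda\rceil$.
\begin{enumerate}
\item We have $\Delta(d,\lambda)\le k^{6k^2}(d+1)^{30/\lambda}$. This bound is achieved by complexes in which each vertex has at most $(k+1)k^{6k^2}d$ neighbors.
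\item If $\lambda\le\frac1{16}$, then $\Delta^+(d,\lambda)\ge(\lambda d/6)^{1/(200\lambda)}$.
\end{enumerate}
\end{theorem}

Thus, for large $d$ and $\frac{\log\log d}{\log d}\le\lambda\le\frac1{16}$, both $\Delta(d,\lambda)$ and $\Delta^+(d,\lambda)$ are $d^{\Theta(1/\lambda)}$, with absolute implied constants.

Polynomial growth does not depend on our convention about weights:

\begin{theorem}\label{conventions}
Let $0<\lambda<1$.
\begin{enumerate}
\item Put $k=\lceil36/\lambda^2\rceil$. For every $d\ge k$ there are arbitrarily large $d$-dimensional one-sided $\lambda$-local spectral expanders \emph{with constant weights} and degree at most $k^{6k^2}\binom dk$.
\item In a $d$-dimensional two-sided $\lambda$-local spectral expander with arbitrary weights, the number of facets at each vertex, counted \emph{without multiplicity}, is at least
$$\prod_{m=2}^d\Big(1+\frac{1/\lambda-1}{m}\Big)=\Omega_\lambda\big(d^{\,1/\lambda-1}\big).$$
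\end{enumerate}
\end{theorem}

In particular, for fixed $\lambda\le\frac12$ the two-sided optimum is still $d^{\Theta(1/\lambda)}$ if one simply counts facets.

\subsection{Raising the dimension of an expander}

Part (1) of Theorem \ref{main} is a case of the following result.

\begin{theorem}\label{lift}
Let $k\ge15$ and let $Y$ be a $k$-dimensional one-sided $\frac1k$-local spectral expander. For every $d\ge1$ there is an explicit $d$-dimensional two-sided $\frac{14}k$-local spectral expander $X$ with vertex set $Y(0)\times\{1,\dots,d\}$ and
$$\deg X\le\binom{d+k}{k}^2\deg Y.$$
If $d\ge k$, then $Y$ is a simplicial retract of $X$.
\end{theorem}

The closest earlier constructions are those of \cite{LMY,Gol}. There, a facet distributes $d+1$ labels between the two ends of an edge of a graph, which can be done in exponentially many ways. We make two changes. First, the graph is replaced by $Y$, so that a facet is spread over $k+1$ vertices. Second, the points above a vertex of $Y$ are ordered and are filled from the bottom up. A facet over a given simplex is then described by $k+1$ integers, so there are only polynomially many. Points in the same column become strongly correlated, and we control this correlation by a discrete Hardy inequality. The complex $X$ is a skeleton of the result.

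\begin{remark}
Theorem \ref{main} also improves on $\exp(d^2)$ when $\lambda$ decreases with $d$. For $\lambda=d^{-a}$ with $0<a<1$ it gives $\Delta(d,\lambda)\le\exp(O(d^{2a}\log d))$, which is subexponential for $a<\frac12$.

We do not determine the optimal degree when $\lambda=O(1/d)$, and our upper bound gives nothing new there. We do reduce the range $\lambda\ge1/d$ to its endpoint, up to a constant factor in $\lambda$. Indeed, for $d\ge k\ge15$, Theorem \ref{lift} and Lemma \ref{skeleton} give
$$\Delta(d,\tfrac{14}k)\le\binom{d+k}k^2\Delta^+(k,\tfrac1k),\qquad
\Delta^+(k,\tfrac1k)\le\binom dk\Delta^+(d,\tfrac1k).$$
Also, for one-sided expanders with constant weights, we only place the exponent of $d$ between $\Omega(1/\lambda)$ and $O(1/\lambda^2)$.
\end{remark}

\subsection{Application to vanishing of cohomology}

By Garland's method \cite{Gar,BS}, a $d$-dimensional one-sided $\lambda$-local spectral expander has $H^k(X;\R)=0$ whenever $1\le k<d$ and $\lambda<\frac1{k+1}$. The order of this threshold cannot be improved by taking $d$ much larger than $k$ and asking for two-sided expansion in all links.

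\begin{corollary}\label{cohomology}
For all $d>k\ge15$ there is an infinite bounded-degree family of $d$-dimensional two-sided $\frac{14}k$-local spectral expanders $X$ with $H^k(X;\R)\ne0$.
\end{corollary}

\paragraph*{\textbf{Organization}}
Section \ref{prelim} expresses local spectral expansion through variances and recalls the complexes from which we start. Section \ref{compositions} proves two inequalities for random compositions of an integer. Section \ref{upper} contains the construction and Section \ref{lower} the lower bounds.

\section{Preliminaries}\label{prelim}

\subsection{Weighted complexes and their links}

All complexes are finite and pure. Let $X$ be $d$-dimensional, with a weight $w(F)>0$ on each facet $F$. The empty set counts as a face. For any set of vertices $\tau$ we write $w(\tau)=\sum_{F\supseteq\tau}w(F)$, and we abbreviate $\tau\cup\{v\}$ to $\tau+v$. The \emph{codimension} of a face $\tau$ is $d+1-|\tau|$.

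Given a face $\tau$, choose a facet $F\supseteq\tau$ with probability $w(F)/w(\tau)$. We write $\E_\tau$ and $\Var_\tau$ for the expectation and variance under this choice. The probability that $v\in F$ is
$$\pi_\tau(v)=\frac{w(\tau+v)}{w(\tau)}.$$
In particular $\pi_\tau(v)=1$ for $v\in\tau$. For a function $f:X(0)\to\R$ define the random variable
$$S_f=\sum_{v\in F\setminus\tau}f(v).$$

Suppose that $\tau$ has codimension $m\ge2$. The vertices of its link are the $v\notin\tau$ with $\pi_\tau(v)>0$. The random walk on them is
$$(A_\tau f)(u)=\sum_{v\notin\tau+u}\frac{w(\tau+u+v)}{(m-1)\,w(\tau+u)}\,f(v).$$
It fixes the constants and is self-adjoint for the inner product $\langle f,g\rangle_\tau=\E_\tau S_{fg}$. Its \emph{non-trivial eigenvalues} are those on the orthogonal complement of the constants.

\begin{definition}
Let $0\le\lambda<1$. The complex $X$ is a one-sided (respectively, two-sided) $\lambda$-local spectral expander if, for each face $\tau$ of codimension at least $2$, the non-trivial eigenvalues of $A_\tau$ are at most $\lambda$ (respectively, lie in $[-\lambda,\lambda]$).
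\end{definition}

\subsection{Expansion and variance}

The next lemma is a form of the standard relation between local expansion and spectral independence \cite{ALO}.

\begin{lemma}\label{variance}
Let $\tau$ have codimension $m\ge2$ and let $\lambda\ge0$. All eigenvalues of $A_\tau$ are at least $-\frac1{m-1}$. The non-trivial ones are at most $\lambda$ if and only if
\begin{equation}\label{var}
\Var_\tau S_f\le\big(1+(m-1)\lambda\big)\,\E_\tau S_{f^2}\qquad\text{for all }f.
\end{equation}
\end{lemma}

\begin{proof}
Expanding the square gives
$$\E_\tau S_f^2=\langle f,f\rangle_\tau+(m-1)\langle f,A_\tau f\rangle_\tau.$$
The left side is non-negative, which proves the first assertion. Since $\E_\tau S_f=\langle f,1\rangle_\tau$, the identity also shows that the upper bound on the eigenvalues is equivalent to \eqref{var} for $f$ orthogonal to the constants. Adding a constant to such an $f$ does not change the left side of \eqref{var}, because $|F\setminus\tau|=m$ is fixed, and it does not decrease the right side.
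\end{proof}

Note that \eqref{var} always holds for $m=1$.

\subsection{Skeleta}

Let $Z$ be a weighted complex whose facets have $n\ge d+1$ vertices. We weight its $d$-skeleton by giving each $d$-face $\sigma$ the weight $w(\sigma)$.

\begin{lemma}\label{skeleton}
Let $X$ be the $d$-skeleton of $Z$. For $|\tau|\le d-1$, the walk $A_\tau$ is the same in $X$ and in $Z$. Moreover, $\deg X\le\binom{n-1}d\deg Z$.
\end{lemma}

\begin{proof}
For each face $\eta$ of $X$ we have $w_X(\eta)=\binom{n-|\eta|}{d+1-|\eta|}w_Z(\eta)$. Hence the edge weights in the two links of $\tau$ are proportional. Vertex weights are multiplied by $\binom{n-1}d$, and the least facet weight does not decrease.
\end{proof}

\subsection{Quotients of affine buildings}

We use the following trickle-down theorem.

\begin{theorem}[\cite{Opp}]\label{trickle}
Let $Y$ be a $k$-dimensional complex with constant weights, where $k\ge2$. Suppose that $Y$ and all its links of dimension at least $1$ are connected. Suppose also that the non-trivial eigenvalues of all its one-dimensional links are at most $\gamma$, where $0\le\gamma<\frac1k$. Then $Y$ is a one-sided $\frac{\gamma}{1-(k-1)\gamma}$-local spectral expander.
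\end{theorem}

\begin{corollary}\label{base}
For every $k\ge2$ there are arbitrarily large $k$-dimensional one-sided $\frac2{k^2}$-local spectral expanders $Y$ with constant weights, with $\deg Y\le k^{6k^2}$ and with $H^k(Y;\R)\ne0$.
\end{corollary}

\begin{proof}
Choose a prime $q$ with $k^4\le q\le2k^4$. By \cite{LSV}, the building of $\mathrm{PGL}_{k+1}(\mathbb F_q((t)))$ has arbitrarily large finite connected quotient complexes $Y$ in which each vertex link is the flag complex of non-zero proper subspaces of $\mathbb F_q^{k+1}$.

The links of non-empty faces are spherical buildings, so those of positive dimension are connected. The one-dimensional ones are complete bipartite graphs or incidence graphs of projective planes of order $q$. Their non-trivial eigenvalues are at most $\frac{\sqrt q}{q+1}\le k^{-2}$. Theorem \ref{trickle} gives the bound $\frac1{k^2-k+1}\le\frac2{k^2}$ in all links.

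The degree of $Y$ is the number of complete flags in $\mathbb F_q^{k+1}$, which is at most
$$\prod_{i=1}^k2q^i\le(4k^4)^{k^2}\le k^{6k^2}.$$
Finally, each $(k-1)$-face lies in $q+1>k+1$ facets. So $Y$ has more $k$-faces than $(k-1)$-faces, and $H^k(Y;\R)\ne0$.
\end{proof}

\section{Random compositions}\label{compositions}

Fix integers $k\ge2$ and $r\ge0$. In this section $(s_0,\dots,s_k)$ is chosen uniformly among the $\binom{r+k}k$ tuples of non-negative integers with sum $r$.

The first lemma says that the coordinates are almost uncorrelated. The method, which diagonalizes a conditional expectation on polynomials, is the one used for Kac's walk by Carlen, Carvalho and Loss \cite{CCL}.

\begin{lemma}\label{decouple}
For all functions $G_0,\dots,G_k:\{0,\dots,r\}\to\R$,
$$\Var\Big(\sum_{i=0}^kG_i(s_i)\Big)\le\Big(1+\frac2k\Big)\sum_{i=0}^k\Var G_i(s_i).$$
\end{lemma}

\begin{proof}
Put $(TG)(x)=\E[G(s_1)\mid s_0=x]$. Since $(s_0,s_1)$ is exchangeable, $T$ is self-adjoint with respect to the law of $s_0$.

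Given $s_0=x$, the tuple $(s_1,\dots,s_k)$ is uniform among those with sum $R=r-x$. The sum of $\binom{s_1}j$ over these tuples is the coefficient of $z^R$ in $z^j(1-z)^{-j-k}$. Therefore
$$\E\Big[\binom{s_1}j\;\Big|\;s_0=x\Big]=\frac{\binom{R+k-1}{j+k-1}}{\binom{R+k-1}{k-1}}=\frac{\binom{r-x}j}{\binom{j+k-1}j}.$$
So $T$ is triangular in the basis $\binom xj$, $0\le j\le r$, and its eigenvalues are
$$\kappa_j=(-1)^j\binom{j+k-1}j^{-1}.$$
For $j\ge1$ we have $-\frac1k\le\kappa_j\le\frac2{k(k+1)}$.

Choose an orthonormal eigenbasis $e_0=1,e_1,\dots,e_r$ and write $G_i=\sum_jx_{ij}e_j$. Then
$$\Var\Big(\sum_iG_i(s_i)\Big)=\sum_{j\ge1}\Big[(1-\kappa_j)\sum_ix_{ij}^2+\kappa_j\Big(\sum_ix_{ij}\Big)^2\Big].$$
The $j$-th term is at most $\max\{1-\kappa_j,\,1+k\kappa_j\}\sum_ix_{ij}^2$, and this maximum is at most $1+\frac2k$. Since $\Var G_i(s_i)=\sum_{j\ge1}x_{ij}^2$, the lemma follows.
\end{proof}

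The second lemma is a discrete Hardy inequality for one coordinate.

\begin{lemma}\label{hardy}
For all real numbers $c_0,\dots,c_r$,
$$\E\Big(\sum_{h=0}^{s_0}c_h\Big)^2\le\Big(1+2\sqrt{\frac rk}+\frac{4r}k\Big)\,\E\sum_{h=0}^{s_0}c_h^2.$$
\end{lemma}

\begin{proof}
We may assume $r\ge1$. For $0\le h\le r$, the probability that $s_0\ge h$ is $P_h=\binom{r-h+k}k\big/\binom{r+k}k$. Hence, for $h<r$,
$$\frac{P_{h+1}}{P_h}=\frac{r-h}{r-h+k}\le\beta,\qquad\text{where }\beta=\frac r{r+k}.$$
It follows that $P_{\max\{h,h'\}}\le\beta^{|h-h'|/2}\sqrt{P_hP_{h'}}$, and so
\begin{align*}
\E\Big(\sum_{h=0}^{s_0}c_h\Big)^2&=\sum_{h,h'}c_hc_{h'}P_{\max\{h,h'\}}\\
&\le\sum_{h,h'}\beta^{|h-h'|/2}\,\frac{c_h^2P_h+c_{h'}^2P_{h'}}2
\le\frac{1+\sqrt\beta}{1-\sqrt\beta}\sum_hc_h^2P_h.
\end{align*}
The last sum is $\E\sum_{h\le s_0}c_h^2$. With $x=r/k$, the factor in front of it is
$$\big(\sqrt{1+x}+\sqrt x\big)^2=1+2x+2\sqrt{x+x^2}\le1+2\sqrt x+4x.\qedhere$$
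\end{proof}

\section{Expanders of polynomial degree}\label{upper}

\begin{definition}
Let $Y$ be a weighted $k$-dimensional complex and let $n\ge k+1$. The complex $Y[n]$ has vertex set $Y(0)\times\{1,\dots,n-k\}$. For each facet $\sigma$ of $Y$ and each tuple $t=(t_u)_{u\in\sigma}$ of \emph{positive} integers with sum $n$, it has a facet
$$F(\sigma,t)=\{(u,h):u\in\sigma,\ 1\le h\le t_u\}$$
of weight $w(\sigma)$.
\end{definition}

The facets $F(\sigma,t)$ are distinct and have $n$ vertices each. There are $\binom{n-1}k$ of them for each $\sigma$, so
\begin{equation}\label{degree}
\deg Y[n]\le\binom{n-1}k\deg Y.
\end{equation}
If $Y$ has constant weights, then so does $Y[n]$.

Conditioning on a face of $Y[n]$ only imposes lower bounds on the numbers $t_u$. After these are subtracted, what remains is again a uniform composition. This lets us treat all links at once.

\begin{proposition}\label{links}
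Let $k\ge2$ and let $Y$ be a $k$-dimensional one-sided $\mu$-local spectral expander. Put $L=1+\max\{\frac2k,k\mu\}$. For every face $\tau$ of $Y[n]$ of codimension $m$ and every function $f$,
$$\Var_\tau S_f\le L\Big(1+2\sqrt{\frac mk}+\frac{4m}k\Big)\,\E_\tau S_{f^2}.$$
\end{proposition}

\begin{proof}
Let $\rho$ be the projection of $\tau$ to $Y$. Put $a_u=\max\{h:(u,h)\in\tau\}$ for $u\in\rho$, and $a_u=1$ for all other vertices $u$ of $Y$. Then $F(\sigma,t)\supseteq\tau$ if and only if $\sigma\supseteq\rho$ and $t_u\ge a_u$ for all $u\in\sigma$. The number
$$r=n-\sum_{u\in\sigma}a_u=n-\sum_{u\in\rho}a_u-(k+1-|\rho|)$$
is the same for all facets $\sigma\supseteq\rho$. It is non-negative because $\tau$ is a face, and $r\le m$ because $|\tau|\le\sum_{u\in\rho}a_u$.

In particular, the number of admissible tuples $t$ does not depend on $\sigma$. A random facet containing $\tau$ is therefore obtained as follows. Choose $\sigma\supseteq\rho$ with probability $w(\sigma)/w(\rho)$. Then choose $(s_u)_{u\in\sigma}$ uniformly among the non-negative integer tuples with sum $r$, and set $t_u=a_u+s_u$.

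For $0\le h\le r$ and $u$ in a facet containing $\rho$, let $c_{u,h}=f(u,a_u+h)$, except that $c_{u,0}=0$ when $u\in\rho$. Put $G_u(s)=\sum_{h=0}^sc_{u,h}$. The vertices $(u,h)$ with $u\in\rho$ and $h\le a_u$ belong to every facet containing $\tau$, and they include all of $\tau$. Hence
\begin{equation}\label{split}
S_f=\text{const}+\sum_{u\in\sigma}G_u(s_u),\qquad S_{f^2}\ge\sum_{u\in\sigma}\sum_{h=0}^{s_u}c_{u,h}^2.
\end{equation}

Given $\sigma$, each $s_u$ has the law of the variable $s_0$ of Section \ref{compositions}. Let $g(u)$ and $b(u)$ be the mean and the variance of $G_u(s_0)$. They do not depend on $\sigma$. By Lemma \ref{decouple},
$$\Var_\tau(S_f\mid\sigma)\le L\sum_{u\in\sigma}b(u).$$
Next, $\E_\tau[S_f\mid\sigma]$ equals $\sum_{u\in\sigma\setminus\rho}g(u)$ plus a constant. The codimension of $\rho$ in $Y$ is at most $k+1$. So \eqref{var}, applied in $Y$, gives
$$\Var_\tau\big(\E_\tau[S_f\mid\sigma]\big)\le(1+k\mu)\,\E_\rho\sum_{u\in\sigma\setminus\rho}g(u)^2\le L\,\E_\rho\sum_{u\in\sigma}g(u)^2.$$
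(If $\rho$ is a facet, the left side is zero.) By the law of total variance,
$$\Var_\tau S_f\le L\,\E_\rho\sum_{u\in\sigma}\big(b(u)+g(u)^2\big)=L\,\E_\rho\sum_{u\in\sigma}\E\,G_u(s_0)^2.$$
Now apply Lemma \ref{hardy} to each $G_u$, and use $r\le m$ and the inequality in \eqref{split}.
\end{proof}

For large $m$ this bounds the non-trivial eigenvalues by $O(L/k)$. As in \cite{DK}, we remove the links of small codimension by passing to a skeleton.

\begin{proof}[Proof of Theorem \ref{lift}]
Let $Z=Y[d+k]$ and let $X$ be its $d$-skeleton. A face $\tau$ with $|\tau|\le d-1$ has codimension $m\ge k+1$ in $Z$. We apply Proposition \ref{links} with $\mu=\frac1k$ and $L=2$. Since $m/k\ge1$, the constant in that proposition is at most
$$\frac{14m}k\le1+(m-1)\frac{14}k.$$
By Lemma \ref{variance}, the non-trivial eigenvalues of $A_\tau$ in $Z$ lie in $[-\frac1k,\frac{14}k]$. By Lemma \ref{skeleton} the same holds in $X$. That lemma and \eqref{degree} also give
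$$\deg X\le\binom{d+k-1}d\binom{d+k-1}k\deg Y\le\binom{d+k}k^2\deg Y.$$
The map $(u,h)\mapsto u$ is a simplicial map from $X$ to $Y$. If $d\ge k$, then $u\mapsto(u,1)$ is a simplicial section of it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
For $k=\lceil14/\lambda\rceil$ we have $15\le k\le15/\lambda$. Apply Theorem \ref{lift} to the complexes of Corollary \ref{base}, and use $\binom{d+k}k\le(d+1)^k$. A neighbor of $(u,h)$ lies over a vertex of a facet of $Y$ containing $u$. There are at most $(k+1)\deg Y$ such vertices of $Y$, and $d$ vertices of $X$ lie over each.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cohomology}]
Apply Theorem \ref{lift} to the complexes of Corollary \ref{base}. As $Y$ is a retract of $X$, the non-zero space $H^k(Y;\R)$ embeds in $H^k(X;\R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conventions}(1)]
Take $X=Y[d+1]$ with $Y$ as in Corollary \ref{base}. Its weights are constant, and \eqref{degree} gives the bound on the degree. Proposition \ref{links} applies with $L=1+\frac2k$. For $m\ge2$ we have $\frac{\sqrt m}{m-1}\le\sqrt2$ and $\frac m{m-1}\le2$. So, by Lemma \ref{variance}, the non-trivial eigenvalues in every link are at most
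$$\frac2k+\Big(1+\frac2k\Big)\Big(\frac{2\sqrt2}{\sqrt k}+\frac8k\Big)\le\frac6{\sqrt k}\le\lambda,$$
where the first inequality uses $k\ge36$.
\end{proof}

\section{Lower bounds on the degree}\label{lower}

\subsection{One-sided expanders}

In this subsection, $X$ is a $d$-dimensional one-sided $\lambda$-local spectral expander with $0<\lambda\le\frac1{16}$. Put $j=\lfloor\frac1{16\lambda}\rfloor$, so that $j\ge1$ and $j\ge\frac1{32\lambda}$.

We show that a pair of distant facets can be replaced by another pair, closer by at most a constant factor, whose intersection is lighter by a factor exponential in $1/\lambda$.

\begin{lemma}\label{descent}
Let $F,F'$ be facets with $m=|F\setminus F'|\ge1/\lambda$. Then there are facets $G,G'$ such that
$$G\cap G'\ne\emptyset,\qquad|G\setminus G'|\ge\frac m6,\qquad w(G\cap G')\le\Big(\frac34\Big)^jw(F\cap F').$$
\end{lemma}

\begin{proof}
The face $\tau=F\cap F'$ has codimension $m$, so $\sum_{v\notin\tau}\pi_\tau(v)=m$. The sets $F\setminus\tau$ and $F'\setminus\tau$ are disjoint. Hence one of the two facets, which we call $G$, satisfies $\sum_{v\in G\setminus\tau}\pi_\tau(v)\le\frac m2$. For $\tau\subseteq\eta\subseteq G$ define
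$$D(\eta)=\sum_{v\in G}\max\Big\{\frac34-\pi_\eta(v),\,0\Big\}.$$
Then $D(\tau)\ge\frac m4$.

We claim that if $D(\eta)>0$, then there is $v\in G\setminus\eta$ with
\begin{equation}\label{step}
w(\eta+v)\le\tfrac34\,w(\eta)\qquad\text{and}\qquad D(\eta+v)\ge D(\eta)-2\lambda m.
\end{equation}
Let $U=\{v\in G:\pi_\eta(v)<\frac34\}$. This set is non-empty and disjoint from $\eta$, and $\pi_\eta$ is positive on it. The codimension of $\eta$ is between $1$ and $m$, and $1+\lambda m\le2\lambda m$. So \eqref{var}, applied to the indicator function of $U$, gives
$$\sum_{v\in U}\pi_\eta(v)\sum_{u\in U}\big(\pi_{\eta+v}(u)-\pi_\eta(u)\big)=\Var_\eta S_{1_U}\le2\lambda m\sum_{v\in U}\pi_\eta(v).$$
Thus the inner sum on the left is at most $2\lambda m$ for some $v\in U$. For this $v$,
$$D(\eta+v)\ge\sum_{u\in U}\Big(\frac34-\pi_{\eta+v}(u)\Big)\ge D(\eta)-2\lambda m,$$
and $w(\eta+v)=\pi_\eta(v)w(\eta)\le\frac34w(\eta)$. This proves the claim.

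Since $2\lambda mj\le\frac m8$, we can apply \eqref{step} $j$ times, starting from $\tau$. We obtain a non-empty face $\eta\subseteq G$ with $w(\eta)\le(\frac34)^jw(\tau)$ and $D(\eta)\ge\frac m8$. For a random facet $G'\supseteq\eta$,
$$\E_\eta|G\setminus G'|=\sum_{v\in G}\big(1-\pi_\eta(v)\big)\ge\frac43D(\eta)\ge\frac m6.$$
Choose $G'\supseteq\eta$ with $|G\setminus G'|\ge\frac m6$. Then $\eta\subseteq G\cap G'$, so $w(G\cap G')\le w(\eta)$.
\end{proof}

\begin{proposition}\label{distance}
Any two facets $F,F'$ of $X$ satisfy
$$w(F\cap F')\ge w_{\min}\,\big(\lambda\,|F\setminus F'|\big)^{1/(200\lambda)}.$$
\end{proposition}

\begin{proof}
Put $\alpha=\frac1{200\lambda}$. From $6^4<(\frac43)^{25}$ and $j\ge\frac1{32\lambda}$ we get $6^\alpha(\frac34)^j<1$.

We may assume $F\ne F'$. Among all pairs of distinct facets, take one that minimizes the ratio $w(F\cap F')/|F\setminus F'|^\alpha$. If $|F\setminus F'|\ge1/\lambda$, then Lemma \ref{descent} produces a pair of distinct facets with a smaller ratio. So the minimizing pair has $|F\setminus F'|<1/\lambda$, and the minimum is at least $w_{\min}\lambda^\alpha$.
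\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Degrees are at least $1$, so we may assume $\lambda d\ge6$. A facet of $X$ meets at most $(d+1)\deg X$ facets. Hence every sufficiently large member $X$ of a bounded-degree family has two disjoint facets. Lemma \ref{descent}, applied to them, gives facets $G,G'$ with a common vertex $v$ and with $|G\setminus G'|\ge d/6$. By Proposition \ref{distance},
$$\deg X\ge\frac{w(v)}{w_{\min}}\ge\frac{w(G\cap G')}{w_{\min}}\ge\Big(\frac{\lambda d}6\Big)^{1/(200\lambda)}.\qedhere$$
\end{proof}

\subsection{Two-sided expanders}

Here only the lower bound on the spectrum of the one-dimensional links is needed.

\begin{proof}[Proof of Theorem \ref{conventions}(2)]
Put $\ell=\frac1\lambda-1$. Let $\eta$ be a face of codimension $2$, let $v\notin\eta$, and put $p=\pi_\eta(v)$. In the link of $\eta$, the indicator function $1_v$ has squared norm $p$, and its projection on the constants has squared norm $p^2/2$. Therefore
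$$0=\langle1_v,A_\eta1_v\rangle_\eta\ge\frac{p^2}2-\lambda\Big(p-\frac{p^2}2\Big).$$
This gives $\ell p\le2(1-p)$, that is,
\begin{equation}\label{two}
\ell\,w(\eta+v)\le2\big(w(\eta)-w(\eta+v)\big).
\end{equation}

Now let $\tau$ have codimension $m\ge2$ and let $v\notin\tau$. Sum \eqref{two} over all faces $\eta\supseteq\tau$ of codimension $2$ with $v\notin\eta$. A facet containing $\tau+v$ is counted $m-1$ times on the left. A facet containing $\tau$ but not $v$ is counted $\binom m2$ times on the right. We obtain $\ell\,\pi_\tau(v)\le m(1-\pi_\tau(v))$, and so
$$\pi_\tau(v)\le\frac m{m+\ell}.$$
Let $F$ be a facet containing a vertex $v_0$. Adding the other vertices of $F$ one at a time gives
$$\frac{w(F)}{w(v_0)}\le\prod_{m=2}^d\frac m{m+\ell}.$$
The left side sums to $1$ over the facets containing $v_0$. Hence there are at least $\prod_{m=2}^d(1+\ell/m)$ of them.
\end{proof}

\end{document}
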